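# Accelerated log-concave sampling with $\kappa^{1/2+o(1)}d^{o(1)}$ gradient queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be smooth and strongly convex on $\mathbb R^d$, with condition number $\kappa$. For every $\nu>0$ we sample from $\pi\propto e^{-V}$ to accuracy $\varepsilon$, from a cold start, with $C_\nu\sqrt\kappa\,(d\kappa/\varepsilon)^\nu$ gradient queries. This attains the optimal exponents of $\kappa$ and of $d$ simultaneously.

## 1. Introduction

Let $V\in C^2(\mathbb R^d)$ satisfy $\mu I\preceq\nabla^2V\preceq LI$, and put $\kappa=L/\mu$. Nesterov's method minimizes $V$ with $O(\sqrt\kappa\log(1/\varepsilon))$ gradients in any dimension. Ushiyama et al. [1] obtain an accelerated rate for minimizing $\mathrm{KL}(\cdot\,|\,\pi)$, but each of their iterations is an exact optimization over transport maps. They ask for explicit methods that keep the acceleration. The underlying question is whether about $\sqrt\kappa$ evaluations of $\nabla V$ suffice to sample from $\pi$ in high dimension.

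The main previous upper bounds are:

- $d^{o(1)}$ for $\kappa=2$, by OpenAI [2], extended to $\kappa\,(d\kappa/\varepsilon)^{o(1)}$ by Guo et al. [3];
- $\widetilde O(\kappa^{2/3}d^{1/3})$, by Chen, Chewi, Rakhlin and Zhang [4];
- $\widetilde O(\sqrt\kappa\,d^{1/4})$ from a warm start [5, 6];
- $\widetilde O(\sqrt\kappa\,d)$ from a cold start, by Lu and Luo [7].

To our knowledge, every earlier bound that is sublinear in $\kappa$ carries a fixed power of $d$, even from a warm start. In the other direction, $\Omega(\min\{\sqrt\kappa,d\})$ queries are necessary for Gaussians [8, 9], and $\exp(\Omega(\log^{1/3}d))$ are necessary already for $\kappa=2$ [10].

**Theorem 1.** For every $\nu>0$ there are a constant $C_\nu$ and a randomized algorithm with the following property. Given $\mu$, $L$, $\varepsilon\in(0,1/4)$ and a point $x_0$ with $|\nabla V(x_0)|\le\sqrt\mu$, it makes at most
$$C_\nu\,\sqrt\kappa\,(d\kappa/\varepsilon)^{\nu}$$
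queries to $\nabla V$ on every run, and its output is within $\varepsilon$ of $\pi$ in total variation. The same holds with KL divergence in place of total variation.

Nesterov's method finds such an $x_0$. For $\kappa\le d^2$ the bound is optimal up to a subpolynomial factor, and by [10] that factor cannot be made polylogarithmic. The constants are very large. Unlike in [4–7], the dependence on $1/\varepsilon$ is subpolynomial rather than polylogarithmic.

**Outline.** There are two obstacles to adding momentum to the sampler of [2]. First, it computes smoothed gradients only up to isotropic noise, and absorbing that noise requires too much friction. Second, its high-order integrators are accurate only on typical trajectories, whereas a kinetic chain started cold is far from typical. We arrange never to meet both obstacles at once.

- Section 3 reduces sampling to about $\sqrt\kappa$ momentum updates, called kicks.
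- Section 4 builds a kick that adds no isotropic noise but works only in equilibrium. It turns one sample into a second, independent sample at cost about $\sqrt\kappa$.
- Section 5 uses these cheap extra samples to compute smoothed gradients with very small noise.
- Section 6 uses such gradients to build a kick that works arbitrarily far from equilibrium.
- Section 7 reduces condition number $\kappa$ to about $\sqrt M$ cold problems of condition number $\kappa/M$, and recurses. The extra samples need no cold starts, so their cost does not compound.

Section 3 is a discrete-time relative of Lu's entropy–Wasserstein argument [11], on a proximal phase space like those of [5, 6]. The centering flow and the absorption of noise in Section 4 are adapted from [2]. We give that construction in full because we need additional properties of it.

## 2. Preliminaries

### Conventions

Fix a large $n\ge d+\kappa+1/\varepsilon$. A *power* is $n^\rho$ for a constant $\rho>0$. The symbol $\zeta$ denotes a *negligible* quantity: for any prescribed $c$, it is at most $n^{-c}$ once the orders and iteration constants of the construction are chosen large enough. Thus $\zeta$ absorbs polynomial factors. Constants $C$, $O(\cdot)$ and the exponents in "polylog" may depend on these choices, but not on $n$, $d$ or $V$.

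The letters $G,G'$ denote fresh standard Gaussians, $|\cdot|$ is the Euclidean or Hilbert–Schmidt norm, and $\|Z\|=(\mathbb E|Z|^2)^{1/2}$. Inside $W_2$, TV and KL we write random variables for their laws. An $m$-strongly log-concave law satisfies the Poincaré inequality with constant $1/m$ and Talagrand's inequality $W_2^2\le(2/m)\mathrm{KL}$.

We analyze each algorithm as if its sampling subroutines were exact. There are polynomially many calls, so negligible TV errors in them are harmless. Section 7 accounts for finding their starting points. The base case is the following result.

**Theorem A** ([3, Theorem 1], based on [2]). For every $\nu>0$, one can sample from $\pi$ to TV error $\varepsilon$ with $C_\nu\kappa\,(d+\kappa+\varepsilon^{-1}+|\nabla V(x_0)|^2/L)^\nu$ gradient queries, starting from any point $x_0$.

### Gaussian smoothing

For convex $V$ define
$$e^{-V_s}=e^{-V}*N(0,sI),\qquad \pi_s\propto e^{-V_s},\qquad g_s=\nabla V_s,\qquad \pi^{y,s}\propto e^{-V(x)-|x-y|^2/2s}.$$
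The following facts are standard. With $X\sim\pi^{y,s}$,
$$g_s(y)=\frac{y-\mathbb EX}{s}=\mathbb E\nabla V(X),\qquad \partial_sV_s=\tfrac12(\Delta V_s-|g_s|^2),\tag{1}$$
$$\frac{\mu}{1+\mu s}I\preceq\nabla^2V_s\preceq\min(L,1/s)I,\qquad W_2(\pi^{y,s},\pi^{y',s})\le|y-y'|.\tag{2}$$
In particular $\|g_s\|^2_{L^2(\pi_s)}=\mathbb E\Delta V_s\le d/s$.

For a tensor $T$ of order at least two, let $|T|_*$ be its largest operator norm over all splits of the indices into two nonempty groups. Then $|T|\le\sqrt d\,|T|_*$. We use the all-split cumulant bound of [2, Section 3].

**Lemma B.** If a random vector has exponential moments and Poincaré constant $\beta$, then for $j\ge2$ its $j$th cumulant tensor has $|\cdot|_*\le C_j\beta^{j/2}$.

Derivatives of $g_s$ are cumulants under $\pi^{y,s}$. Applying Lemma B to $X$ and to $(X,\nabla V(X)/L)$ gives
$$|\nabla^jV_s|_*\le C_j\min(L,1/s)\,s^{1-j/2}\qquad(j\ge2).\tag{3}$$

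If $T\cdot T'$ is a contraction along one index, then $|T\cdot T'|_*\le|T|_*|T'|_*$. Indeed, in any split, one of the two tensors has an input index and the other has an output index, so the operator is a composition of a split of each. The chain rule produces only repeated contractions of this kind. Hence bounds in $|\cdot|_*$ pass to compositions and to ODE flows.

### Smoothness in time

For $\varrho\propto e^{-E}$, let $\nabla^*u=\nabla E\cdot u-\operatorname{div}u$, acting on one index of a tensor field $u$.

**Lemma 2.** Let $\varrho$ be strongly log-concave with $|\nabla^jE|_*\le C_jR^j$ for $j\ge2$. Put $\|u\|_k=\sum_{j\le k}R^{-j}\|\nabla^ju\|_{L^2(\varrho)}$. Let $A$ be a tensor field with $|\nabla^jA|_*\le C_j\alpha R^j$ for $j\ge0$.

(a) We have $\|\nabla u\|_k+\|\nabla^*u\|_k\le CR\|u\|_{k+1}$. If $Au$ contracts some but not all indices of $A$, then $\|Au\|_k\le C\alpha\|u\|_k$.

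(b) If $A$ is a matrix field, the flow $\dot x=A(x)p$, $\dot p=-\nabla^*A(x)$ preserves $\varrho\otimes N(0,I)$. If $|\nabla^jF|_*\le C_jR^j$ for $j\ge1$, then in equilibrium $\|\frac{d^j}{dt^j}F(x_t)\|\le C_j(\alpha R)^j\sqrt d$ for $j\ge1$.

*Proof.* Part (a) follows from the Leibniz rule and the identities
$$\|\nabla^*u\|^2=\mathbb E\big[\operatorname{tr}(\nabla u\,\nabla u)+\langle u,\nabla^2E\,u\rangle\big],\qquad \nabla\nabla^*u=\nabla^*\nabla u+\nabla^2E\,u.$$
The vector field in (b) has linear growth. Its generator is the antisymmetric operator $\nabla_p^*A^{\mathsf T}\nabla_x-\nabla_x^*A\nabla_p$. Apply (a) in $x$, and with $R=1$ in $p$. ∎

The case $A=I$ is the Hamiltonian flow.

For $|\tau|<1$, let $q_\tau^y$ be the law of
$$a=\tau(X-y)+\sqrt{1-\tau^2}\,G,\qquad X\sim\pi^{y,1}.\tag{4}$$
With $s=1-\tau^2$, its density is $(2\pi)^{-d/2}\exp(-|a|^2/2-V_s(y+\tau a)+V_1(y))$, and $X$ given $a$ has law $\pi^{y+\tau a,s}$. If $y\sim\pi_1$, then $y+\tau a\sim\pi_s$. By (1), $\partial_\tau\log q^y_\tau=-\nabla^*g_s$. So these laws are transported by the *probability flow*
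$$a'(\tau)=-\Gamma(\tau),\qquad\Gamma(\tau)=g_{1-\tau^2}(y+\tau a(\tau)),\qquad a(0)\sim N(0,I).\tag{5}$$

**Lemma 3.** For every convex $V$, every $y$ and $j\ge1$, we have $\|\Gamma^{(j)}(\tau)\|\le C_j\sqrt d\,(1-\tau^2)^{-j-1/2}$. Moreover, $a^{(j)}(0)$ depends only on $a(0)$ and the first $j$ cumulants of $X-y$.

*Proof.* Let $D=\partial_\tau-g_s\cdot\nabla_a$ and $T_j=\nabla^jV_s(y+\tau a)$. From (1),
$$DT_j=\nabla^*T_{j+1}+\tau\sum T_{i+1}\cdot T_{j-i+1},$$
where the sum is over nonempty proper subsets of the $j$ indices, and $i$ is the size of the subset. Also
$$[D,\nabla]=\tau T_2\nabla,\qquad[D,\nabla^*]=\tau\nabla^*T_2,\qquad(\nabla^*T_{j+1})u=\nabla^*(T_{j+1}u)+T_{j+1}\nabla u.$$
Consider words in $\nabla$ and $\nabla^*$, of weight 1, and in partial contractions with $T_j$, of weight $j\ge2$. A partial contraction with $T_i\cdot T_j$ is a composition of two letters. So $D$ turns a word into a sum of words with weight larger by two.

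Now $Dg_s=\nabla^*T_2$ is a word of weight 3 applied to the identity matrix. Lemma 2(a) with $R=s^{-1/2}$, together with (3), gives the bound. For the last assertion, expand (5) at $\tau=0$ using (1). Only $\nabla^iV_1(y)$ with $i\le j$ occur. ∎

Suppose that $\|F^{(k)}\|\le C_k\theta^{-k}P$ for all $k\geq1$, with $P$ polynomial in $n$. On an interval shorter than $\theta$ by a power, interpolation at a constant number of nodes then reproduces $F$, its integrals and its derivative with negligible $L^2$ error. We use Gauss nodes, so the quadrature weights for a whole interval are positive.

### Sources

A *source* for a vector $v$, with *noise* $\sigma$ and *bias* $e$, is a routine whose runs are independent and within $W_2$-distance $e$ of $N(v,\sigma^2I)$. The algorithm knows $\sigma$ but need not know $v$. We use four rules.

1. The noise can be padded to any larger value.
2. Sources for $v_i$ give a source for $\sum c_iv_i$, with noise at most $\sum|c_i|\sigma_i$ and bias $\sum|c_i|e_i$.
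3. A source for $v$ is a source for $v'$, with additional bias $|v-v'|$.
4. Suppose each run first draws random data, conditionally on which it is a source for $v$ with noise $\sigma$ and bias $e$. If $v\sim N(v_0,\sigma_0^2I)$, the routine is a source for $v_0$ with noise $(\sigma^2+\sigma_0^2)^{1/2}$ and bias $\|e\|$.

Random biases are always estimated in $L^2$.

**Lemma 4.** From a source for $y$ with noise $\sigma=O(1)$ and bias $e$, one can draw $X$ with $W_2(X,\pi^{y,1})\le e+\zeta$. This takes $O(\log n)$ runs of the source and $O(\log n)$ samples from laws $\pi^{z,t}$ with known $z$ and $1/C\le t\le1$.

*Proof.* Write $\hat y$ for a fresh run. Start with $X\sim\pi^{\hat y,1}$, which has error at most $e+\sigma\sqrt d$. Repeatedly redraw $X\sim\pi^{z,t}$, with $t=1/(1+\sigma^2)$ and $z=t\hat y+(1-t)X$. When $e=0$ this is the proximal sampler [12, 13] for $\pi^{y,1}$, which preserves that law. By (2), each step changes an error $w$ into at most $te+(1-t)w$. ∎

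## 3. From kicks to samples

Assume $\mu I\preceq\nabla^2V\preceq I/8$, and put $\gamma=\sqrt\mu$. Write $q^y_\pm=q^y_{\pm1/2}$. Let $\Pi_\pm$ be the law of $(y,a)$ when $y\sim\pi_1$ and $a\sim q^y_\pm$. Its density is proportional to $\exp(-|a|^2/2-V_{3/4}(y\pm a/2))$. Hence the drift $(y,a)\mapsto(y+a,a)$ sends $\Pi_+$ to $\Pi_-$.

**Definition.** A *kick* with error function $\eta(y,a)\ge0$ is a Markov kernel $a\mapsto a'$, depending on $y$, with the following properties. For every $y$ and every law of $a$, put $K=\mathrm{KL}(a\,|\,q_-^y)$ and $\bar\eta=\mathbb E\eta(y,a)$. Then:

- **(K1)** $\mathrm{KL}(a'\,|\,q_+^y)\le(1+\gamma/4)K+\bar\eta$.
- **(K2)** There is a random vector $Z$ with $W_2^2(Z,\pi^{y,1})\le CK+\bar\eta$ and $|\mathbb E[a'-a+\nabla V(Z)]|^2\le C\gamma^2K+\bar\eta$.

One step of the *kinetic chain* starts from $(y_k,a_k)$. With probability $\gamma$ it redraws $a_k$ from $q_-^{y_k}$. It then applies the kick to obtain $a_{k+1}$, and sets $y_{k+1}=y_k+a_{k+1}$. Let $H_k=\mathrm{KL}((y_k,a_k)\,|\,\Pi_-)$, and let $\eta_k$ be the mean of the error function at step $k$.

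**Lemma 5.** Let $T\ge2/\gamma$, and choose $\mathbf k\in\{1,\dots,T-1\}$ with probabilities proportional to $k(T-k)$. Then
$$W_2^2(y_{\mathbf k},\pi_1)\le\frac{C}{\gamma T}\frac{H_0}{\mu}+\frac C{\mu^2}\sum_{k<T}\eta_k.$$

*Proof.* Let $K_k$ be the mean conditional divergence of $a_k$ given $y_k$ from $q_-^{y_k}$, and let $\Phi_k=W_2^2(y_k,\pi_1)$. Convexity of KL and (K1) give $H_{k+1}\le H_k-\gamma K_k/2+\eta_k$. With $H=H_0+\sum\eta_k$, it follows that
$$\sum_kK_k\le2H/\gamma,\qquad\Phi_k\le4H/\mu.\tag{6}$$

Couple $y=y_k$ optimally with $y^*\sim\pi_1$, and put $u=y-y^*$. Given $(y,y^*)$, couple $a_k$ optimally with $a^*_-\sim q_-^{y^*}$, and $a_{k+1}$ with $a_+^*\sim q_+^{y^*}$. Both $y^*-a_-^*$ and $y^*+a_+^*$ have law $\pi_1$. Therefore, for $k\geq1$,
$$\Phi_{k+1}-2\Phi_k+\Phi_{k-1}\le\mathbb E\big[2\langle u,a_{k+1}-a_k+g_1(y^*)\rangle+|a_{k+1}-a_+^*|^2+|a_k-a_-^*|^2\big].\tag{7}$$

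Work conditionally on $(y,y^*)$. Couple $X\sim\pi^{y,1}$ and $X^*\sim\pi^{y^*,1}$ by stationary Langevin diffusions with a common Brownian motion. Put $v=X-X^*-u$ and $\Delta=\nabla V(X)-\nabla V(X^*)$. Since $\dot v=-v-\Delta$, stationarity gives $\|v\|\le\|\Delta\|$. By (4), $W_2(q^y_\pm,q_\pm^{y^*})\le\|\Delta\|/2$. So by Talagrand's inequality, the last two terms of (7) contribute at most $\|\Delta\|^2+C(K+\bar\eta)$, where $K$ and $\bar\eta$ are the values at this $y$.

Couple the vector $Z$ of (K2) optimally with $X$. Put $w=Z-X$ and $\Delta'=\nabla V(Z)-\nabla V(X^*)$. Co-coercivity and strong monotonicity give
$$\langle u+v+w,\Delta'\rangle\ge4|\Delta'|^2+\tfrac\mu2|u+v+w|^2.$$
Hence $\langle u,\Delta'\rangle\ge\frac\mu4|u|^2+2|\Delta'|^2-\frac3{16}|v+w|^2$. Since $|\Delta'-\Delta|\le|w|/8$, we obtain
$$\mathbb E\langle u,\Delta'\rangle\ge\tfrac\mu4|u|^2+\tfrac12\|\Delta\|^2-\|w\|^2.$$
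The refreshment changes the mean of $a_k$ by at most $\gamma\sqrt{2K}$. Together with (K2), this gives $\mathbb E[a_{k+1}-a_k]+g_1(y^*)=-\mathbb E\Delta'+r$ with $|r|^2\le C(\mu K+\bar\eta)$. Substituting into (7), the terms $\|\Delta\|^2$ cancel, and
$$\Phi_{k+1}-2\Phi_k+\Phi_{k-1}\le-\tfrac\mu4\Phi_k+C(K_k+\eta_k/\mu).$$
Multiply by $k(T-k)$ and sum. By summation by parts, the left side is at least $-2\sum\Phi_k$. Now use (6) and the convexity of $W_2^2$. ∎

In the next proposition, a *local call* samples from the potential $V$ plus an isotropic quadratic of curvature at least $\delta$.

**Proposition 6.** Let $1/\delta$ and $B$ be powers, and let $\mu I\preceq\nabla^2V\preceq\delta I$ with $\mu\ge n^{-C}$. Suppose that kicks with $\gamma=\sqrt\mu$ are available for $V$ plus any isotropic quadratic of curvature in $[0,2\delta]$. Then there is a kernel $P$, using $O(B\mu^{-1/2}\log n)$ kicks and local calls, with the following properties.

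(i) If the error functions are uniformly negligible, then $\mathrm{TV}(P(x,\cdot),\pi)\le\zeta\,(1+W_2(x,\pi))$ for every point $x$.

(ii) Suppose instead that the kicks send $q_-^y$ exactly to $q_+^y$, and that their error functions have negligible mean under $\Pi_-$. Then $\mathbb E_{x\sim\pi}\mathrm{TV}(P(x,\cdot),\pi)\le\zeta$. If $x\sim\pi$, every kick receives an input with the law $\Pi_-$ of its potential.

*Proof.* Put $t=\max(1/(B\mu),1/\delta)$. A *phase* acts on $x$ as follows.

1. Draw $z=x+\sqrt t\,G$ and $x'\sim\pi^{z,t}$.
2. Put $y_0=x'+G'$, and form $a_0$ by (4) with $X=x'$ and $\tau=-1/2$.
3. Run the kinetic chain with $T=\lceil C'B/\gamma\rceil$, and return $x''\sim\pi^{y_{\mathbf k},1}$.

Joint convexity and data processing give $H_0\le\mathrm{KL}(x'|\pi)\le W_2^2(x,\pi)/2t$. For a large constant $C'$, Lemma 5 and (2) give
$$W_2^2(x'',\pi)\le\tfrac12W_2^2(x,\pi)+C\mu^{-2}\sum\eta_k.$$
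Run $O(\log n)$ phases and then step 1 once more. With step 1 exact, Pinsker's inequality proves (i). For (ii), apply the same estimate conditionally on the starting point and then average. The unconditioned chain is stationary, so the averaged errors are negligible.

If $t=1/\delta$, step 1 is a local call. Otherwise implement it recursively, starting from $x$, with strong convexity $B\mu$ in place of $\mu$. A kick remains a kick when $\gamma$ increases, the depth is constant, and the added curvatures sum to at most $2\delta$. In case (i), $W_2(x,\pi^{z,t})$ has second moment at most $n^C(1+W_2^2(x,\pi))$, by (2). In case (ii), $x$ given $z$ has law exactly $\pi^{z,t}$. Both claims follow by induction.

The number of calls satisfies $Q(\mu)\le C\log n\,(B\mu^{-1/2}+Q(B\mu))$. Since $\log n\ll\sqrt B$, this gives the stated bound. ∎

## 4. From one sample to two

### A gradient source with a visible seed

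**Proposition 7.** Let $1/\delta$ be a power, let $V$ be strongly convex with $\nabla^2V\preceq\delta I$, and let $\nu>0$. For each $s\le1$ there is a routine that takes a source for $y$, with noise $O(\sqrt s)$ and bias $e$, and outputs
$$\sigma W+\sum_iw_i\nabla V(X_i),\qquad\sigma=\sqrt{\delta s}.\tag{8}$$
The weights $w_i\ge0$ are deterministic and sum to 1. The *seed* $W\sim N(0,I)$ is a fixed linear combination of Gaussians drawn by the routine. For a function $\eta$ with $\|\eta\|_{L^2(\pi_s)}\le\zeta$:

(a) the routine is a source for $g_s(y)$, with noise $\sigma$ and bias $\delta(Ce+\eta(y))$;

(b) $W_2(X_i,\pi^{y,s})\le Ce+\eta(y)$ for each $i$.

It uses at most $n^\nu$ gradient queries, runs of the source, and samples from laws $\pi^{z,t}$ with $t\le1$.

*Proof.* Fix a large integer $r_*$, and define $R$ by $R^{4r_*}=\delta^{-1/2}$. For $r\le r_*$ we build routines $\mathcal R_r$ at all scales $s\le1$. They have the stated properties, except that $\sigma=R^{4r}\delta\sqrt s$ and $\|\eta\|\le E_r$, where
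$$E_0\le C\sqrt d,\qquad E_r\le CR^{2-4r}E_{r-1}+\zeta.\tag{9}$$
Then $E_{r_*}\le C\delta^{r_*/4}\sqrt d+\zeta$, which is negligible.

Fix a negligible threshold $s_{\min}=n^{-C}$. If $r=0$ or $s\le s_{\min}$, use a single point $X_1$, a run of the source. For an independent $X\sim\pi^{y,s}$ we have $\|X_1-X\|\le e+C\sqrt{sd}+s|g_s(y)|$. This gives (a) and (b) with $\|\eta\|\le C\sqrt{sd}$.

Otherwise we use $\mathcal R_{r-1}$, and also $\mathcal R_r$ at scale $s/R^2$. Rescale to $s=1$, so that the Hessian bound becomes $L=\delta s$. Put
$$s'=R^{-2},\qquad\bar\tau=\sqrt{1-s'},\qquad t_*=2/(R^{4r}L)\ge1.$$

*Step 1: a centering flow.* Let $\Psi(y,\omega)$ be the value at $\bar\tau$ of the flow (5) started at $\omega$. Define $A(a)=\partial_y\Psi(y,\omega)$, where $a=\Psi(y,\omega)$. By (3) and Grönwall's lemma, the $j$th derivatives of $\Psi-\omega$ have $|\cdot|_*\le C_jLR^{j-1}$, and the same holds for the inverse flow. Hence $|\nabla^jA|_*\le C_jLR^j$.

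The continuity equation in the parameter $y$ reads
$$\nabla^*A=\nabla_y\log q^y_{\bar\tau}=g_1(y)-g_{s'}(y+\bar\tau a).$$
Run the flow of Lemma 2(b) from $(a_0,p_0)\sim q^y_{\bar\tau}\otimes N(0,I)$, and put $Y_t=y+\bar\tau a_t$. Then
$$\frac{p_0}{t_*}+\frac1{t_*}\int_0^{t_*}g_{s'}(Y_t)\,dt=g_1(y)+\frac{p_{t_*}}{t_*}\sim N(g_1(y),t_*^{-2}I).\tag{10}$$
Since $t_*LR\le2R^{-3}$, Lemma 2 lets us replace time integrals by quadrature at constantly many times $t_i$.

*Step 2: a finite system.* Let $y\sim\pi_1$. The velocity $Ap$ at time $t_i$ can be computed as follows. Run (5) backwards from $a_{t_i}$ to obtain $\omega_i$. Let $y_i(u)$ be the Hamiltonian trajectory of $V_1$ started at $(y,p_{t_i})$. Then
$$Ap_{t_i}=\frac{d}{du}\Big|_{u=0}\big[\Psi(y_i(u),\omega_i)-\omega_i\big].$$
The triple $(y,\omega_i,p_{t_i})$ has law $\pi_1\otimes N(0,I)\otimes N(0,I)$. So by Lemma 2, this derivative is a finite difference on $[0,R^{-2}]$ with weights $O(R^2)$, up to a negligible error.

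Discretize the Hamiltonian trajectories on the same interval. By Lemma 3, we may discretize every probability flow on panels of length about $(1-\tau^2)/R_1$. Here $R_1$ is a power that we choose last.

We obtain $O(R_1\log n)$ nodes $v$, including $y$ and the $Y_{t_i}$. Each node has a Hamiltonian time $u_v$, a parameter $\tau_v\in[0,\bar\tau]$ and a scale $s_v=1-\tau_v^2\ge R^{-2}$. Its law is exactly $\pi_{s_v}$. Up to negligible $L^2$ errors,
$$v=v^\circ+\sum_{v'}b_{vv'}\,g_{s_{v'}}(v'),\qquad v^\circ=\Big(1-\frac{\tau_v}{\bar\tau}\Big)y+\frac{\tau_v}{\bar\tau}Y_0+u_vp_0,\tag{11}$$
with deterministic coefficients satisfying $\sum_{v'}|b_{vv'}|\le Ct_*R^2$.

*Step 3: solving the system with sources.* Draw $p_0$, and draw $X$ by Lemma 4. Let $\hat y$ be a run of the source, padded to noise $\bar\tau R$. By (4), the known vector $\bar\tau^2X+R^{-2}\hat y$ can be coupled to $Y_0$ with error $Ce+\zeta$. Since $0\le1-\tau_v/\bar\tau\le s_v$, we get sources for the $v^\circ$ with noise $O(s_v)$ and bias $Ce+\zeta$.

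Regard these as sources for the nodes $v$, with additional bias of polynomial size. Now iterate (11), applying $\mathcal R_{r-1}$ to the current sources on the right side. The new noise is
$$O(s_v)+Ct_*R^2\cdot R^{4(r-1)}L=O(s_v),$$
so the new sources are again admissible inputs. The old biases and $E_{r-1}$ enter the new biases with the factor $Ct_*R^2L=CR^{2-4r}\le1/R$. After constantly many iterations, the bias at each node is at most $Ce+CR^{2-4r}E_{r-1}+\zeta$.

*Step 4: the output.* Apply $\mathcal R_r$ at scale $s'$ to the sources for the $Y_{t_i}$. Insert the results into the left side of (10), with Gauss weights, and pad the noise to $R^{4r}L$. The output has the form (8), and the coefficient of its seed equals its noise.

Property (a) follows from (10) and rule 4. Property (b) follows because the average of $\pi^{Y_{t_i},s'}$ given $y$ is $\pi^{y,1}$. In both cases $\eta(y)$ is the conditional $L^2$ norm, given $y$, of the errors that do not involve $e$. Constantly many divisions by $R^2$ reach $s_{\min}$, which proves (9).

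The tree of calls has constant depth and branching $O(R_1\log n)$. Its depth does not depend on $R_1$. Taking $R_1$ to be a small enough power gives the cost $n^\nu$. ∎

### A kick in equilibrium

**Proposition 8 (warm calls).** Let $\nu>0$, and let $V$ have condition number $\kappa$. Given $X\sim\pi$, one can produce $X'$ with $\mathrm{TV}((X,X'),\pi\otimes\pi)\le\zeta$, using $\sqrt\kappa\,n^\nu$ queries.

*Proof.* Rescale so that $L=\delta$, where $1/\delta$ is a small power. We build the kicks required by Proposition 6(ii). Their potentials have Hessians at most $3\delta I$, and we again call them $V$.

Put $\tau_1=1/\sqrt2$. If $b\sim q^y_{\pm\tau_1}$ and $W\sim N(0,I)$ are independent, then $(b+W)/\sqrt2\sim q^y_\pm$. Given the input $a$, draw $(b,W)$ from its conditional law given $(b+W)/\sqrt2=a$, with the minus sign. By (4) this takes one local call.

Assume $(y,a)\sim\Pi_-$. Discretize the flow (5) from $b$ over $[-\tau_1,\tau_1]$, on a number of panels that is a small power. Each node has law $\pi_s$ at its own scale $s$. As in Step 3 above, iteration with Proposition 7 gives sources for the nodes with negligible bias. The contraction factor is now $C\delta$.

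Let $\hat g_j$ be final runs of Proposition 7 at the nodes, with seed terms $\sigma_jW_j$. Let $c_j>0$ be the quadrature weights, whose sum is $\sqrt2$. Put
$$a'=\frac1{\sqrt2}\Big(b-\sum_jc_j\hat g_j+\sigma_0W_0\Big),\qquad\sigma_0^2=1-\sum_jc_j^2\sigma_j^2.$$
On average over $y$, the law of $a'$ is within negligible $W_2$-distance of $q_+^y$.

The combination $\sigma_0W_0-\sum c_j\sigma_jW_j$ is a standard Gaussian independent of $(y,b)$. So we may draw the seeds conditionally on this combination being $W$, without changing the joint law. With this choice,
$$a'=a-\sum_iw_i\nabla V(X_i),\qquad w_i\ge0,\quad\sum_iw_i=1.$$
This identity holds for every input. Let $Z=X_i$ with probability $w_i$. Finally add $\sigma'G$ to $a'$. The TV distance to $q_+^y$ is then at most $W_2/\sigma'+C\sigma'd$, which has negligible mean for a suitable negligible $\sigma'$.

For the analysis only, correct $a'$ to $a''$ by a maximal coupling, and $Z$ to $Z''$ by an optimal coupling. Choose these so that an input $q_-^y$ gives exactly $a''\sim q_+^y$ and $Z''\sim\pi^{y,1}$. By data processing and Talagrand's inequality, $a\mapsto a''$ is a kick with error function
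$$\eta(y,a)=2\,\mathbb E\big[|a''-a'|^2+|Z''-Z|^2\,\big|\,y,a\big].$$
This has negligible mean. For the first term, note that $a''\ne a'$ with negligible probability, that $a'$ is $W_2$-close to $q_+^y$, and that $q_+^y$ has centered fourth moment $O(d^2)$.

Proposition 6(ii) applies to the corrected kicks. By stationarity, the corrected and actual algorithms agree except with negligible probability. The local calls have condition number at most 2 and are covered by Theorem A. There are $O(B\sqrt{\kappa/\delta}\log n)$ kicks, so small enough powers give the stated cost. ∎

## 5. Smoothed gradients with very small noise

A *cold call* samples from a given potential with no previous sample available. One cold call followed by $N-1$ warm calls gives $N$ independent samples.

**Proposition 9.** Let $V$ be strongly convex with $\nabla^2V\preceq LI$, let $R$ be a power, and let $n^{-C}\le\sigma\le R^{-3}$. A source for $y$ with noise $\sigma$ and bias $e$ can be turned into a source for $g_1(y)$ with noise $R^6\sigma$ and bias $Ce+\zeta$, uniformly in $y$.

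Each run uses polylog runs of the given source, polylog cold calls, and $\sigma^{-2}\,$polylog warm calls. The potentials in these calls have dimension $O(d)$ and condition number $O(1+L)$, and their gradients cost $O(1)$ queries.

*Proof.* Put $\theta=R^{-2}$. Interpolate the function $\Gamma$ of (5) at constantly many nodes $\tau_i\in[0,\theta]$, and write $\Gamma_i=\Gamma(\tau_i)$. We have $\Gamma(0)=g_1(y)$, and the Lagrange polynomials have derivatives $O(1/\theta)$. So for $0<\tau\le\theta$, up to negligible errors,
$$a(\tau_i)=a(\tau)+\sum_jb_{ij}\Gamma_j,\qquad b_{ij}=O(\theta),\tag{12}$$
$$g_1(y)-\frac{a(0)}\tau=-\frac{a(\tau)}\tau+\sum_ic_i\Gamma_i,\qquad c_i=O(\tau/\theta),\tag{13}$$
$$g_1(y)=\Gamma(\tau)+\sum_ic_i'\Gamma_i,\qquad c_i'=O(\tau/\theta).\tag{14}$$

*Step 1: large noise.* We prove the following for every convex $V$, by induction on $r$. A source for $y$ with noise $O(1)$ and bias $e$ gives a source for $g_1(y)$ with noise $2R^3$ and bias $C(e+R^{-r}\sqrt d)$. It uses polylog runs, and polylog samples from laws $\pi^{z,t}$ with $1/C\le t\le1$. By rescaling, the corresponding statement then holds at all scales comparable to 1.

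For $r=0$, draw $X$ by Lemma 4 and output $\hat y-X+2R^3G$.

Assume the claim for $r$. It has the following consequence.

> **(P)** Sources for $y$ and $\theta a(\tau)$, with noise $O(1)$ and bias $e$, give sources for the $\Gamma_i$ with noise $O(R^3)$ and bias $C(e+R^{-r}\sqrt d)$.

To see this, start with the source for $g_1(y)$, which is a source for each $\Gamma_j$ with additional bias $O(\sqrt d)$. By (12) we get sources for $y+\tau_ia(\tau_i)$, with noise $O(1+\theta^2R^3)=O(1)$. The claim turns these into new sources for the $\Gamma_i$. Each such iteration multiplies the old bias by $C\theta^2$, which proves (P).

Now take $\tau=R^{-3}$. Draw $X$ by Lemma 4, and draw $G$. By (4), we have a source for $a(\tau)/\tau$ with noise $O(1)$ and bias $Ce+\zeta$. Evaluate the right side of (13) using (P). Its conditional noise is $O(R^2)$, and its bias is $C(e+R^{-r-1}\sqrt d)$. The left side has law $N(g_1(y),R^6I)$. Rule 4 and padding complete the induction. From now on we take $r$ so large that $R^{-r}\sqrt d$ is negligible.

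*Step 2: small noise at a known point.* Translate so that $y=0$, and let $m=-g_1(0)$ be the mean of $\pi^{0,1}$. An average of many samples has small noise, but that noise is not Gaussian. We match its cumulants to those of a combination of few samples, for which Step 1 supplies the correction.

Fix a large constant $k$ and distinct reals $\alpha_1,\dots,\alpha_k$ with $\sum\alpha_j=0$ and $\sum\alpha_j^2=1$. The map to the first $k$ power sums has a nonzero Vandermonde Jacobian at $\alpha$. So there is a constant $c>0$ such that, for every $N\geq1$, some reals $\beta_1,\dots,\beta_k$ satisfy
$$\sum_j\beta_j=0,\qquad\sum_j\beta_j^i+c^iN^{1-i/2}=\sum_j\alpha_j^i\quad(2\le i\le k).$$
With independent samples from $\pi^{0,1}$, put
$$S=\frac c{\sqrt N}\sum_{i\le N}X_i+\sum_j\beta_jX_j',\qquad Z=\sum_j\alpha_jX_j''.$$
Both $S-c\sqrt Nm$ and $Z$ are centered, and both are 1-strongly log-concave by Prékopa's theorem. Their first $k$ cumulants agree.

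Write the law of $Z$ as $\tilde\pi^{0,1}$ for a convex potential $\tilde V$, and mark its flow (5) with tildes. For $1/C\le t\le1$, a sample from $\tilde\pi^{z,t}$ takes one cold call for the joint law of the $k$ copies. That law has condition number $O(1+L)$. Thus (P) is available for $\tilde V$.

Take $\tau=R^{-3}$. By Lemma 3 and Taylor's theorem, the vector
$$\tau(S-c\sqrt Nm)+\sqrt{1-\tau^2}\,G$$
can be coupled to $\tilde a(\tau)$ with error $C\tau^{k+1}\sqrt d$. Since $\tilde g_1(0)=0$, identity (13) gives, up to a negligible error,
$$c\sqrt Nm+\frac{\tilde a(0)}\tau=S+\frac{\sqrt{1-\tau^2}}\tau G-\sum_ic_i\tilde\Gamma_i.\tag{15}$$
Suppose we have a source for $c\sqrt Nm$ with noise $2R^3$ and bias $e'$. After drawing $S$ and $G$, it gives a source for $\tilde a(\tau)$ with noise 2 and bias $\tau e'+\zeta$. Then (P) and (15) give a new source for $c\sqrt Nm$, with noise $2R^3$ and bias at most $e'/R+\zeta$.

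Start from $S+2R^3G$, whose bias is at most $\sqrt d$, and repeat constantly many times. We obtain a source for $g_1(0)$ with noise $O(R^3/\sqrt N)$ and negligible bias. It uses polylog cold calls and $N\,$polylog warm calls.

*Step 3: small noise at an unknown point.* Take $\tau=\sigma/\sqrt{1+\sigma^2}$. Draw $X$ by Lemma 4, and put $z=\tau^2X+(1-\tau^2)\hat y$. By (4), this known vector can be coupled to $y+\tau a(\tau)$ with error $Ce+\zeta$.

Step 2 at the point $z$ and scale $1-\tau^2$, with $N=\lceil\sigma^{-2}\rceil$, gives a source for $\Gamma(\tau)$ with noise $O(R^3\sigma)$ and bias $Ce+\zeta$. Also, $(\theta/\tau)(z-y)$ gives a source for $\theta a(\tau)$, with noise $O(1)$ and bias $C\theta e/\tau+\zeta$. By (P), the sum in (14) has a source with noise $O(R^5\sigma)$ and bias $Ce+\zeta$. Add the two sources and pad. ∎

## 6. A kick far from equilibrium

**Proposition 10.** Let $s\ge1$, and let $U$ be $V_s$ plus a convex isotropic quadratic, with $\nabla^2U\preceq I/8$. Let $1/h$ be a power, and let $n^{-C}\le\gamma\le1$. Then $U$ has a kick with a uniformly negligible error function.

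If the input divergence $K$ has polynomial mean, the kick can be simulated to negligible TV error with $h^{-1}\,$polylog cold calls and $sh^{-2}\gamma^{-1}\,$polylog warm calls. These calls have condition number $O(1+Ls)$.

Far from equilibrium, a polynomial integrator can have a large residual. We cancel its mean effect by a random jump. We then show that the remaining effect is dominated by the entropy dissipated when we stop at a random time.

### Construction

In this section $\pi^{y,1}$ and $q^y_\tau$ refer to $U$. Fix $y$. For $z=(x,\xi)\in\mathbb R^{2d}$ put
$$\mathcal H(z)=\tfrac12|z|^2+U(y+x),\qquad\varrho\propto e^{-\mathcal H},\qquad\ell_t(z)=\tfrac12(-x\cos t+\xi\sin t),\qquad\beta=\tfrac{\sqrt3}2.$$
By (3), $|\nabla^j\mathcal H|_*\le C_j$ for $j\ge2$. If $(z,W)\sim\varrho\otimes N(0,I)$, then $a=\ell_t(z)+\beta W$ has law $q^y_{-(\cos t)/2}$. We call this the *reference law* at time $t$. It goes from $q^y_-$ to $q^y_+$ as $t$ goes from 0 to $\pi$.

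Let $J(x,\xi)=(\xi,-x)$. For any path $z_t$, with residual $r_t=J\nabla\mathcal H(z_t)-\dot z_t$, we have
$$\frac d{dt}\ell_t(z_t)=-\tfrac12\sin t\;\nabla U(y+x_t)-\ell_t(r_t).\tag{16}$$

A *substep* starts from $a$ at a time $t_0$. Let $I=[t_0,\min(t_0+h,\pi)]$. For a large constant $m$, let $\mathcal I$ be interpolation at $m+1$ equispaced nodes of $I$, including its endpoints. Let $\lambda$ be the average of the uniform law on $I$ and the uniform law on the nodes. Put $b^2=h\gamma$.

1. Draw $(z,W)$ from $\varrho\otimes N(0,I)$ conditioned on $\ell_{t_0}(z)+\beta W=a$. Put $W'=\sqrt{1-b^2}\,W+bG$.
2. Let $z_t$ be the collocation polynomial defined by $z_{t_0}=z$ and $\dot z=J\,\mathcal IF$, where $F_t=\nabla\mathcal H(z_t)$. Its residual is $r=J(F-\mathcal IF)$.
3. With probability $2/3$, draw $\mathbf t\sim\lambda$ and put $z'=z_{\mathbf t}$. Otherwise draw $\mathbf t$ uniformly in $I$ and put $z'=z_{\mathbf t}+3|I|S(\mathbf t)r_{\mathbf t}$. Here $S(t)=\mathbb P(\mathbf t>t)$ is computed over both cases.
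4. Return $\ell_{\mathbf t}(z')+\beta W'$ at time $\mathbf t$.

The collocation equation is a contraction with factor $Ch$. Differentiating it in $z$ gives $|\nabla^j(z_t-z)|_*\le C_jh$ for $j\ge1$.

The kick performs substeps from time 0 until it reaches time $\pi$. Each substep crosses its whole interval with probability at least $1/(3m+3)$. So $C/h$ substeps suffice except with probability $e^{-c/h}$. On that exceptional event, the kick returns a fresh sample from $q_+^y$.

### The entropy estimate

Let $K$ be the divergence of the input of a substep from its reference law. Let $K'$ be that of the output, given the random choices in step 3. Put $\mathcal K(t)=\mathrm{KL}((z_t,W')\,|\,\varrho\otimes N(0,I))$.

**Lemma 11.** For every input law, $\mathbb EK'\le K+\zeta(1+K)$ and $|I|^{-1}\int_I\mathcal K\le CK+\zeta$.

*Proof.* Put $\Lambda=h^{-1/2}$. We start with two general inequalities.

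First, if $|\nabla^jv|_*\le C_j$ for all $j\ge1$, then
$$\mathbb E|\nabla v(z)|^2\le\Lambda\,\mathbb E|v(z)|^2+\zeta.\tag{17}$$
To prove this, condition on $a$. The conditional potential of $z$ has bounded Hessian. Integration by parts shows that the conditional norms $\alpha_j=\|\nabla^jv\|$ satisfy $\alpha_j^2\le\alpha_{j-1}(\alpha_{j+1}+C\alpha_j)$. If $\alpha_1>\sqrt\Lambda\,\alpha_0$, then $\alpha_{j+1}/\alpha_j\ge\sqrt\Lambda/2$ for all $j$ up to any fixed order. Since $\alpha_j\le C_j\sqrt d$, it follows that $\alpha_1$ is negligible.

Second, let a reference law have a potential $E$ with bounded Hessian, and let $\|\nabla v\|_{\rm op}\le1/2$. By the change of variables formula, applying $\mathrm{id}+v$ to any law changes its divergence by
$$\mathbb E[E(\cdot+v)-E-\log\det(I+\nabla v)]\le\mathbb E\nabla^*v+C\,\mathbb E(|v|^2+|\nabla v|^2).\tag{18}$$

*Entropy production.* For a function $v$ of $z$, define
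$$\delta_t(v)=\mathbb E\big[\langle F_t,v\rangle-\operatorname{tr}\big(\nabla v\,(\nabla z_t)^{-1}\big)\big].$$
This is $\mathbb E\nabla^*v$ with $v$ viewed as a function of $z_t$. We have $\mathcal K(t_0)\le K$ and $\delta_t(JF_t)=0$. Hence $\frac d{dt}\mathcal K(t)=\delta_t(\dot z_t)=-\delta_t(r_t)$, and
$$\mathbb E\mathcal K(\mathbf t)\le K-\int_IS(t)\,\delta_t(r_t)\,dt.$$
By (18), the first-order contribution of the jump cancels this integral exactly.

Let $Q_j$ be the projection in $L^2(\lambda)$ onto the orthogonal complement of the polynomials of degree at most $j$. Put $N_j=\mathbb E\int|Q_jF|^2d\lambda$. Because $\lambda$ has atoms at the nodes, $\mathcal I$ is bounded on $L^2(\lambda)$. Consequently,
$$\mathbb E\int|r|^2d\lambda\le CN_m,\qquad\mathbb E\int|Q_{i+1}z|^2d\lambda\le Ch^2N_i\quad(i\le m).\tag{19}$$
Let $\bar{\mathcal K}$ be the divergence of $(z',W')$, averaged over the choices in step 3. By (17), (18) and (19),
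$$\bar{\mathcal K}\le K+Ch^2\Lambda N_m+\zeta.\tag{20}$$

*Dissipation.* Put $a_t=\ell_t(z_t)+\beta W'$. Under the reference law, $z$ given $a_t$ has potential $\mathcal H(z)+|a_t-\ell_t(z)|^2/2\beta^2$. Let $D(t)$ be the mean divergence of the actual law of $z_t$ given $a_t$ from this conditional law. Put $\bar D=\int D\,d\lambda$. The chain rule gives
$$\mathbb EK'\le\bar{\mathcal K}-\tfrac23\bar D.\tag{21}$$

*Dissipation controls the residual.* Fix a large constant $k$. We claim that for $j=k(i+1)\le m$,
$$N_j\le C\Lambda\bar D+ChN_i+\zeta(1+K).\tag{22}$$
Let $v=Q_jF$. Apply (18) conditionally on $a_t$, to the field $-\vartheta v_t$ with $\vartheta=c/\Lambda$. The resulting divergence is nonnegative. Using (17), we get
$$\delta_t(v_t)\le D(t)/\vartheta+C\vartheta\Lambda\,\mathbb E|v_t|^2+\beta^{-1}\mathbb E\langle W',\ell_t(v_t)\rangle+\zeta.$$
Integrate against $\lambda$. The term $\langle F_t,v_t\rangle$ in $\delta_t(v_t)$ gives $N_j$. For small $c$, the second term on the right gives at most $N_j/4$.

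The map $\ell_t$ is within $h^k$ of a polynomial of degree at most $j$, and $\mathbb E|W'|^2\le2d+4K$. By orthogonality, the term containing $W'$ gives at most $N_j/4+\zeta(1+K)$.

It remains to bound the trace term. Write $\nabla z_t=I+M_t+\nabla(Q_{i+1}z)_t$. Here $M_t$ is a polynomial of degree at most $i+1$ with operator norm $O(h)$. In Hilbert–Schmidt norm,
$$(\nabla z_t)^{-1}=\sum_{p<k}(-M_t)^p+O\big(|\nabla(Q_{i+1}z)_t|+h^k\sqrt d\big).$$
The sum has degree at most $j$, so it is orthogonal to $\nabla v$. By (17) and (19), the trace term is therefore at most
$$C(\Lambda N_j+\zeta)^{1/2}(\Lambda h^2N_i+\zeta)^{1/2}\le N_j/4+C\Lambda^2h^2N_i+\zeta.$$
Since $\Lambda^2h^2=h$, this proves (22).

*Conclusion.* Define $j_0=0$ and $j_{p+1}=k(j_p+1)$, and take $m=j_k$. Talagrand's inequality gives $N_0\le C\,\mathbb E|\nabla\mathcal H(z)|^2\le C(d+K)$. Iterating (22) $k$ times yields $N_m\le C\Lambda\bar D+\zeta(1+K)$. Then (20) becomes
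$$\bar{\mathcal K}\le K+Ch\bar D+\zeta(1+K).$$
Together with (21), this proves the first assertion. Since $\bar D\le\frac32\bar{\mathcal K}$ and $|I|^{-1}\int_I\mathcal K\le3\bar{\mathcal K}$, it also proves the second. ∎

### Proof of Proposition 10

The choices in step 3 do not depend on the state. Condition on them, and let $K_j$ be the divergence after $j\le C/h$ substeps. Lemma 11 gives $\mathbb EK_j\le(1+\zeta)K+\zeta$. Convexity of KL proves (K1).

For (K2), integrate (16). The jump cancels the residual term in expectation. The change from $W$ to $W'$ shifts the mean by at most $b^2\sqrt{2K_j}$ per substep. The total of these shifts is $O(\gamma\sqrt{K+\zeta})$.

Draw $t\in[0,\pi]$ with density $\frac12\sin t$. Let $Z=y+x_t$ in the substep that covers $t$. If the exceptional event leaves $t$ uncovered, take $Z\sim\pi^{y,1}$. By (1) and (4), that event adds an error of at most $\zeta\sqrt{K+\zeta}$ to the mean. Thus
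$$|\mathbb E[a'-a+\nabla U(Z)]|\le C\gamma\sqrt{K+\zeta}.$$
The second part of Lemma 11, summed over the substeps, gives $\mathrm{KL}(Z\,|\,\pi^{y,1})\le CK+\zeta$. Talagrand's inequality proves (K2).

It remains to simulate the kick. To sample from $V_s+|\cdot-w|^2/2t$, draw from $V+|\cdot-w|^2/2(s+t)$ and then make a conditional Gaussian draw. So step 1 takes one cold call.

Apply Proposition 9 at scale $s$, with $R^7=1/h$ and $\sigma=b/(2\sqrt s)$. It turns a source for a point, with noise $b/2$, into a source for $\nabla\mathcal H$ at that point, with noise $O(R^6b)$. In the collocation equation and in $z'$, these gradients have coefficients $O(h)$.

Picard iteration on sources therefore keeps the noise at $b/2$ after padding, and multiplies the bias by $Ch$ in each round. Constantly many rounds give a source for $\ell_{\mathbf t}(z')$, with noise $b/2$ and bias $\zeta(1+|\nabla\mathcal H(z)|)$. Pad its noise to $\beta b$, and add $\beta\sqrt{1-b^2}\,W$. The padding converts the bias into a TV error, and that error has negligible mean. Counting the calls in $C/h$ substeps gives the stated cost. ∎

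## 7. Proof of Theorem 1

Fix $\nu\in(0,1)$, put $M=n^\nu$, and let $\rho>0$ be small. Let $Q(\kappa)$ be the query cost of a cold call with negligible TV error. If $\kappa\le M$, Theorem A gives $Q(\kappa)\le\kappa n^\rho\le\sqrt{\kappa M}\,n^\rho$.

Otherwise put $s=1/(M\mu)$, so that $Ls=\kappa/M$. It suffices to sample $y\sim\pi_s$ and then make one cold call to $\pi^{y,s}$. Rescale so that $1/s=\delta=n^{-\rho}$. By (2),
$$\frac\delta{2M}I\preceq\nabla^2V_s\preceq\delta I.$$
Apply Proposition 6(i) to $V_s$ with $B=n^\rho$, using the kicks of Proposition 10 with $h=n^{-\rho}$. There are $O(n^{3\rho/2}\sqrt M\log n)$ kicks and local calls. As in the proof of Proposition 10, each local call is one cold call of condition number at most $1+2Ls$.

In total we make $n^{5\rho/2}\sqrt M\,$polylog cold calls and $n^{5\rho}M\,$polylog warm calls. All have condition number at most $C\kappa/M$. By Proposition 8,
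$$Q(\kappa)\le n^{3\rho}\sqrt M\;Q(C\kappa/M)+n^{6\rho}M\sqrt{\kappa/M}.$$
So $f(\kappa)=Q(\kappa)/\sqrt\kappa$ satisfies
$$f(\kappa)\le n^{4\rho}f(C\kappa/M)+n^{6\rho}\sqrt M.$$
For large $n$ the recursion has depth at most $2/\nu$. Hence the dimensions and accuracy exponents grow only by constant factors, and
$$f(\kappa)\le n^{\nu/2+\rho(7+8/\nu)}\le n^\nu$$
for small enough $\rho$. Taking $n=\max(n_0(\nu),\,d+\kappa+1/\varepsilon)$ gives the claimed bound.

**Starting points.** Before a call of condition number $\kappa'$, run $\sqrt{\kappa'}\log^2n$ steps of Nesterov's method on its potential, from the starting point of the calling problem. This cost is absorbed in the bounds above. It yields a valid starting point whenever the center of the added quadratic is within distance $\exp(\log^{3/2}n)$.

With exact subroutines, all these centers have polynomial second moments. For the states of the chains, this follows from their entropy bounds. Every other center is a linear combination, with polynomial coefficients, of such states, Gaussians, conditional samples and runs of sources. The targets, noises and biases of those sources have polynomial $L^2$ norms. By Markov's inequality, the starting points are all valid except with negligible probability. Every loop has a deterministic bound, so the query bound holds on every run.

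**KL divergence.** Run the sampler with TV error $\varepsilon'$. Replace its output by $x_0$ if it lies farther than $\varepsilon'^{-1/4}\sqrt{d/\mu}$ from $x_0$. The fourth moment bound for $\pi$ shows that the result $X$ satisfies $w^2:=W_2^2(X,\pi)\le Cd\sqrt{\varepsilon'}/\mu$. The evolution variational inequality for the heat flow [14] and the smoothness of $V$ give
$$\mathrm{KL}(X+\sqrt t\,G\,|\,\pi)\le w^2/t+\sqrt{Ld}\,w+\tfrac L2(w^2+td).$$
Take $t=\varepsilon/(Ld)$, and take $\varepsilon'$ polynomially small in $d\kappa/\varepsilon$. Decreasing $\nu$ by a constant factor completes the proof. ∎

## References

1. K. Ushiyama, Y. Feng, K. Fujii, Y. Fujimoto, N. Isobe. *Wasserstein accelerated proximal gradient algorithms.* arXiv, November 2026.
2. OpenAI. *Subpolynomial query complexity for well-conditioned log-concave sampling.* Preprint, github.com/openai/math, September 2026.
3. W. Guo, B. Yuan, Y. He, J. Liang, M. Tao, Y. Chen. *Subpolynomial-query proximal sampling beyond log-concavity.* arXiv:2611.03442.
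4. F. Chen, S. Chewi, A. Rakhlin, M. S. Zhang. *Exact simulation of diffusions and improved algorithms for log-concave sampling.* arXiv:2608.05022.
5. F. Chen, S. Chewi, J. Lu, M. S. Zhang. *Accelerated high-accuracy sampling from a warm start via the proximal bouncy particle sampler.* arXiv:2609.06905.
6. B. Yuan, W. Guo, Y. Chen. *Reflected proximal dynamics for accelerated high-accuracy log-concave sampling and beyond.* arXiv:2610.16248.
7. J. Lu, Y. Luo. *Entropy hypocoercivity and query complexity for the bouncy particle sampler.* arXiv:2610.25354.
8. S. Chewi, J. de Dios Pont, J. Li, C. Lu, S. Narayanan. *Query lower bounds for log-concave sampling.* Journal of the ACM, 2024.
9. H. Zhou, T. Suzuki. *On complexity of Gaussian sampling.* arXiv:2610.20492.
10. H. Zhou, T. Suzuki. *Towards the query complexity of sampling under strong log-concavity and log-Sobolev inequalities.* arXiv:2611.05813.
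11. J. Lu. *A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics.* Preprint, 2026.
12. Y. T. Lee, R. Shen, K. Tian. *Structured logconcave sampling with a restricted Gaussian oracle.* COLT, 2021.
13. Y. Chen, S. Chewi, A. Salim, A. Wibisono. *Improved analysis for a proximal algorithm for sampling.* COLT, 2022.
14. L. Ambrosio, N. Gigli, G. Savaré. *Gradient Flows in Metric Spaces and in the Space of Probability Measures.* Second edition, Birkhäuser, 2008.
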